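\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\eps{\varepsilon}
\def\bl{\bar\ell}
\def\fa{\mathfrak{a}}
\def\fg{\mathfrak{g}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}
\newcommand{\step}[2]{\medskip\noindent\emph{\textbf{Step~#1. #2.}}\par\nopagebreak\smallskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On the mode-coupling exponents of the dynamical transition for mixed \(p\)-spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mourrat and Schertzer~\cite{MS} showed that the de Almeida-Thouless (AT) criterion can miss the phase transition of a mixed \(p\)-spin glass with Ising spins. In models of this kind, the first singularity met upon cooling is expected to be dynamical, and to obey the mode-coupling theory of the glass transition. We prove the critical laws predicted by this theory for the equilibrium Glauber dynamics. As \(\beta\) increases to the dynamical threshold \(\beta_d\), the autocorrelation approaches a plateau like \(t^{-a}\) and leaves it like \(t^b\), and the relaxation time is of order \((\beta_d-\beta)^{-1/(2a)-1/(2b)}\). The exponents solve G\"otze's equations, with a parameter given by explicit Gaussian integrals. We also obtain the scaling limit on the plateau. The results hold at zero field for every mixture with a non-degenerate discontinuous transition, and in particular for every pure \(p\)-spin model with \(p\ge3\).
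\end{abstract}

\section{Introduction}

\subsection{The model}

Let $\xi_0(r)=\sum_{p\ge2}\beta_pr^p$ be a non-zero polynomial with non-negative coefficients, and let $H_N$ be the centered Gaussian process on $\Sigma_N=\{-1,1\}^N$ such that
\[
\bE\bigl[H_N(\sigma^1)H_N(\sigma^2)\bigr]=N\xi_0\bigl(R(\sigma^1,\sigma^2)\bigr),\qquad R(\sigma^1,\sigma^2)=\frac{\sigma^1\cdot\sigma^2}{N}.
\]
Given $\beta>0$, we put $\xi=\beta^2\xi_0$. The Gibbs measure is proportional to $\exp(\beta H_N)$, and we denote its averages by $\langle\cdot\rangle$. In the \emph{Glauber dynamics} $(\sigma(t))_{t\ge0}$, each spin is resampled at rate one from its conditional law given the others. We draw $\sigma(0)$ from the Gibbs measure and study the autocorrelation
\[
C_{N,\beta}(t)=\bE\,R\bigl(\sigma(0),\sigma(t)\bigr),
\]
where $\bE$ averages over the disorder and the dynamics.

\subsection{The AT line and the dynamical transition}

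Let $Z$ be a standard Gaussian random variable. The generalized AT criterion of Jagannath and Tobasco~\cite{JT} compares with $1$ the quantity
\[
\alpha(q,\beta,h)=\xi''(q)\,\bE\sech^4\bigl(h+\sqrt{\xi'(q)}Z\bigr),
\]
at a solution of $q=\bE\tanh^2(h+\sqrt{\xi'(q)}Z)$. For $h=q=0$, it reads $\xi''(0)\le1$. It is shown in~\cite{MS} that this does not imply replica symmetry: for
\begin{equation}\label{e.MS}
\xi_0(r)=\tfrac12r^2+\tfrac1p(Cr)^p,\qquad p\ge3,\quad C\text{ large},
\end{equation}
the symmetry breaks at some $\beta<1$. One may then ask which instability replaces that of de Almeida and Thouless in such models, and what critical behavior it produces.

For $s\ge0$, let $X_s=s+\sqrt sZ$ and
\[
\psi(s)=\bE\tanh^2X_s=\bE\tanh X_s,\qquad \psi_2(s)=\bE(\tanh''X_s)^2=4\,\bE[\tanh^2X_s\sech^4X_s].
\]
Gaussian integration by parts gives $\psi'=\bE\sech^4X_s$ and $\psi''=\psi_2-2\,\bE\sech^6X_s$. Define
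\[
\Phi_\beta(q)=\psi(\xi'(q)),\qquad \beta_d=\inf\bigl\{\beta>0:\ \Phi_\beta(q)\ge q\text{ for some }q\in(0,1]\bigr\}.
\]
We say that $\xi_0$ has a \emph{simple discontinuous transition} if $\beta_d^2\xi_0''(0)<1$, if $\Phi_{\beta_d}$ has exactly one fixed point $q_d$ in $(0,1]$, and if $\Phi_{\beta_d}''(q_d)<0$. In this case $q_d<1$, the degree of $\xi_0$ is at least $3$, and $\Phi_{\beta_d}'(q_d)=1$. The last equality can be written as
\[
\alpha\bigl(q_d,\beta_d,\xi'(q_d)\bigr)=1.
\]
So an AT instability does occur at $\beta_d$, but at the overlap $q_d$ and in the effective field $\xi'(q_d)$. Our results show how it governs the dynamics.

\subsection{The critical exponents}

With $\xi=\beta_d^2\xi_0$ and $X=X_{\xi'(q_d)}$, we set
\[
\lambda=\frac{\xi'''(q_d)\,\xi''(q_d)^{-3}+4\,\bE[\tanh^2X\sech^4X]}{2\,\bE\sech^6X},\qquad
\varsigma=\frac{2\,\xi'(q_d)}{\beta_d\,\xi''(q_d)^3\,\bE\sech^6X}.
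\]

\begin{proposition}\label{p.static}
The pure models $\xi_0(r)=r^p$ with $p\ge3$, and the models \eqref{e.MS} with $C$ large enough, have a simple discontinuous transition. For every simple discontinuous transition, $\frac12<\lambda<1$.
\end{proposition}

The function $x\mapsto\Gamma(1-x)^2/\Gamma(1-2x)$ increases from $\frac12$ to $1$ on $[-1,0]$, and decreases from $1$ to $0$ on $[0,\frac12)$. We can therefore define $a\in(0,\frac12)$, $b\in(0,1)$ and $\gamma$ by
\begin{equation}\label{e.exponents}
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac{\Gamma(1+b)^2}{\Gamma(1+2b)}=\lambda,\qquad \gamma=\frac1{2a}+\frac1{2b}.
\end{equation}
For $\eps=\beta_d-\beta\ge0$, let $t_\eps=\eps^{-1/(2a)}$ and $\tau_\eps=\eps^{-\gamma}$, both infinite if $\eps=0$. The symbol $\asymp$ means equality up to positive multiplicative constants that depend only on $\xi_0$.

\begin{theorem}\label{t.main}
Suppose that $\xi_0$ has a simple discontinuous transition. For $\beta\le\beta_d$, the limit $C_\beta(t)=\lim_{N\to\infty}C_{N,\beta}(t)$ exists. There are $\eps_0>0$ and $L<\infty$ such that, for $\eps=\beta_d-\beta\in(0,\eps_0]$,
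\begin{align}
C_\beta(t)-q_d&\asymp t^{-a}&&\text{for }1\le t\le t_\eps/L,\label{e.critical}\\
q_d-C_\beta(t)&\asymp(t/\tau_\eps)^b&&\text{for }Lt_\eps\le t\le\tau_\eps,\label{e.vS}\\
\int_0^\infty C_\beta(t)\,dt&\asymp(\beta_d-\beta)^{-\gamma}.\label{e.tau}
\end{align}
For $\beta=\beta_d$, the estimate \eqref{e.critical} holds for all $t\ge1$.
\end{theorem}

The two power laws have exact amplitudes, and they are joined by a scaling function.

\begin{theorem}\label{t.scaling}
Under the same assumption, there is a decreasing function $\cG$ on $(0,\infty)$ such that
\[
\lim_{\beta\uparrow\beta_d}\frac{C_\beta(t\,t_\eps)-q_d}{\sqrt\eps}=\cG(t)\qquad\text{for every }t>0.
\]
It solves
\begin{equation}\label{e.Gotze}
\int_0^t\cG(t-s)\cG(s)\,ds=\int_0^t\bigl(\lambda\cG(s)^2-\varsigma\bigr)\,ds,
\end{equation}
and there are $A_0,B_0>0$ such that $\cG(t)\sim A_0t^{-a}$ as $t\to0$ and $\cG(t)\sim-B_0t^b$ as $t\to\infty$. Moreover, $C_\beta(t)-q_d\sim A_0t^{-a}$ when $1\ll t\ll t_\eps$, including for $\beta=\beta_d$, and $C_\beta(t)-q_d\sim-B_0(t/\tau_\eps)^b$ when $t_\eps\ll t\ll\tau_\eps$.
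\end{theorem}

\begin{remark}
The exponents depend on the mixture. For the pure $3$-spin model, the numerical value $\lambda\approx0.74$ found in~\cite{FLPR} gives $a\approx0.31$, $b\approx0.57$ and $\gamma\approx2.5$. No numerical computation enters the proofs.
\end{remark}

\begin{remark}
The limit $N\to\infty$ is always taken first. We determine the order of the integral in \eqref{e.tau}, but do not prove that its ratio to $\tau_\eps$ converges. We also leave aside external fields and degenerate tangencies of $\Phi_{\beta_d}$.
\end{remark}

\subsection{The mode-coupling theory}

For the Sherrington-Kirkpatrick (SK) model, the prediction of~\cite{AT} has now been proved by Lopatto~\cite{Lop}, and the static phase diagram of the pure models at zero field has been determined by Zhou~\cite{Zh}. The threshold $\beta_d$ was predicted by Kirkpatrick and Thirumalai~\cite{KT}, who related $p$-spin dynamics to the mode-coupling theory of supercooled liquids~\cite{BGS,Leu}. The relations \eqref{e.exponents} and the equation \eqref{e.Gotze} are due to G\"otze~\cite{Go}, and \eqref{e.vS} is called the von Schweidler law. They were obtained by matched asymptotic expansions of a closed integro-differential equation, whose general properties are studied in~\cite{GS}. An equation of this type describes spherical models~\cite{CHS,BDG,DS}, but no such closure is available for Ising spins. The formula for $\lambda$ was predicted with the replica method in~\cite{Cal,FLPR,PR}. For continuous transitions, critical relaxation was discussed by Sompolinsky and Zippelius~\cite{SZ}.

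Rigorous work on this transition has focused on shattering and on slow mixing beyond the threshold~\cite{EMS,GJK,EA,AES}. In particular, El Alaoui~\cite{EA} located shattering for the Ising model at the predicted threshold, to leading order as $p\to\infty$. To our knowledge, the exponents \eqref{e.exponents} had not been established for any microscopic model with a discontinuous transition.

We first reduce the dynamics to one spin coupled to a Gaussian bath. Such descriptions are classical: see~\cite{Gru} for the SK model with initial conditions independent of the disorder, and~\cite{Sz} for a non-rigorous cavity derivation at equilibrium. We include a proof, based on gradient bounds in the style of~\cite{BE} and on planting as in~\cite{EMS,EA}. The two main ingredients come next. One is a second-order expansion of the resolvent of the spin, valid for an arbitrary bath. It uses variational bounds with explicit trial functions, a method familiar from~\cite{LQSY}. The other is a maximum principle in the Laplace variable, which replaces the matched expansions.

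We use one result on the statics. Write $E_0$ for the uniform average on $\Sigma_N$. The Parisi formula~\cite{Gue,P} implies that, for all $h\in\mathbb R$ and $q\in[0,1]$,
\begin{equation}\label{e.RS}
\lim_{N\to\infty}\frac1N\bE\log E_0e^{\beta H_N(\sigma)+h\sum_i\sigma_i}\le\bE\log\cosh\bigl(h+\sqrt{\xi'(q)}Z\bigr)+\frac{\xi(1)-\xi(q)-(1-q)\xi'(q)}2.
\end{equation}

\section{Proof of Theorem~\ref{t.main}}

In Steps 1 to 3, the constants implicit in $\lesssim$ may depend on any quantity that is fixed as $N\to\infty$. Afterwards, they depend only on $\xi_0$. Proposition~\ref{p.static} is proved independently in Section~\ref{s.static}.

\step{1}{Gradient bounds}

Let $H=\beta H_N$. Expanding the covariance in the monomials $\sigma_A=\prod_{i\in A}\sigma_i$, we can write $H=\sum_A\sqrt{v_{|A|}}\,J_A\sigma_A$. Here $J$ is a standard Gaussian vector, $v_k=O(N^{1-k})$, and $v_k=0$ for $k>\deg\xi$. Let $\partial_jf$ be the derivative of the multilinear extension of $f$, and let $\mu_j=\tanh\partial_jH$. The generator of the dynamics is $\cL f=\sum_j(\mu_j-\sigma_j)\partial_jf$, and we write $P_t=e^{t\cL}$. If $h_j$ does not depend on $\sigma_j$, then
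\begin{equation}\label{e.ibp}
\Bigl\langle f\sum_j(\mu_j-\sigma_j)h_j\Bigr\rangle=-\Bigl\langle\sum_j(1-\mu_j^2)h_j\,\partial_jf\Bigr\rangle.
\end{equation}
For unit vectors $u,u'$, we have $\Var(u\cdot\nabla H)\lesssim1$ and $\Var(u\cdot\nabla^2H\,u')\lesssim1/N$. By a union bound over $\sigma$ and over nets, the event $\Omega=\{\max_\sigma\|\nabla^2H(\sigma)\|_{\rm op}\le L\}$ has probability at least $1-e^{-N}$ for $L$ large.

On $\Omega$, we have $\partial_j\mu_k=(1-\mu_k^2)\bigl(\partial_j\partial_kH+O((\partial_j\partial_kH)^2)\bigr)$. Hence the matrix $(\partial_j\mu_k)$ has bounded norm, and $\sum_k(\partial_j\mu_k)^2/(1-\sigma_k\mu_k)\lesssim1$ for every $j$. The product rule $\partial_j(ff')=f\partial_jf'+f'\partial_jf-2\sigma_j\partial_jf\,\partial_jf'$ gives
\begin{multline*}
\cL|\nabla f|^2-2\nabla f\cdot\nabla\cL f=2|\nabla f|^2\\
+\sum_{j,k}\Bigl(2(1-\sigma_k\mu_k)(\partial_j\partial_kf)^2+4\sigma_j\,\partial_j\mu_k\,\partial_jf\,\partial_j\partial_kf-2\,\partial_j\mu_k\,\partial_jf\,\partial_kf\Bigr).
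\end{multline*}
Completing the square, we see that this is at least $-L'|\nabla f|^2$ for a constant $L'$. Differentiating $P_s|\nabla P_{t-s}f|^2$ and $P_s(P_{t-s}f)^2$ in $s$, we obtain on $\Omega$
\begin{equation}\label{e.grad}
|\nabla P_tf|^2\le e^{L't}P_t|\nabla f|^2,\qquad P_tf^2-(P_tf)^2\lesssim P_t|\nabla f|^2.
\end{equation}
If $\widetilde P_t$ is the semigroup of any other Hamiltonian $\widetilde H$, Duhamel's formula then yields
\begin{equation}\label{e.duhamel}
|\widetilde P_tf-P_tf|\lesssim\max|\nabla f|\,\max|\nabla\widetilde H-\nabla H|.
\end{equation}
Coordinates on which neither $f$ nor $H$ depends can be left out of the last factor.

\step{2}{Planting}

Let $\beta\le\beta_d$, and let $\bP$ be the joint law of $H$ and of Gibbs samples $\sigma,\sigma'$. We claim that, for $s,t\ge0$,
\begin{equation}\label{e.selfav}
R(\sigma,\sigma')\to0,\qquad R(P_s\sigma,P_t\sigma)-C_{N,\beta}(s+t)\to0\qquad\text{in $\bP$-probability}.
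\end{equation}
Let $\Xi=E_0e^{H-N\xi(1)/2}$ and $d\bQ=\Xi\,d\bP$. Under $\bQ$, the point $\sigma$ is uniform, and $H$ is the sum of $N\xi(R(\sigma,\cdot))$ and an independent copy of $\beta H_N$. Let $\Xi(r)$ be the contribution to $\Xi$ of the configurations having overlap $r$ with $\sigma$. We bound the indicator of this constraint by $\exp(Nh(R-r))$, where $h=\operatorname{sgn}(r)\xi'(|r|)$. Using $\xi(r)\le\xi(|r|)$ and \eqref{e.RS} with $q=|r|$, we find
\[
\frac1N\bE_\bQ\log\Xi(r)\le I(|r|)+o(1),\qquad I(r)=\bE\log\cosh X_{\xi'(r)}-\frac{(1+r)\xi'(r)-\xi(r)}2.
\]
The error is uniform in $r$, by equicontinuity in $h$. Since $I(0)=0$ and $I'(r)=\frac12\xi''(r)(\Phi_\beta(r)-r)$, we have $I<0$ on $(0,1]$.

By Gaussian concentration, $\bQ(\Xi>e^{\delta N})\to0$ for every $\delta>0$. As $\bQ(\Xi<\frac12)\le\frac12$, it follows that $\bP(\Xi\ge\frac12)\ge e^{-\delta N}/3$ for $N$ large. Gaussian concentration under $\bP$ now shows that $N^{-1}\log\Xi\to0$ in $\bP$-probability. Therefore, events of exponentially small $\bQ$-probability have vanishing $\bP$-probability. Applying this to $\{\sum_{|r|\ge\delta}\Xi(r)>e^{-cN}\}$ for a small $c>0$, we get the first part of \eqref{e.selfav}.

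The planted term has a bounded Hessian, so $\bQ(\Omega)\ge1-e^{-N}$ after enlarging $L$. By \eqref{e.duhamel}, for fixed $\sigma$, the map $J\mapsto R(P_s\sigma,P_t\sigma)$ is $O(N^{-1/2})$-Lipschitz on $\Omega$. Under $\bQ$, it thus concentrates exponentially around a constant, which does not depend on $\sigma$ by gauge symmetry. Hence it also concentrates under $\bP$, where its mean is $C_{N,\beta}(s+t)$ by reversibility.

\step{3}{One spin in a Gaussian bath}

Let $e_t(x)=e^{-tx}$. By the spectral theorem, $C_{N,\beta}(t)=\int e_t\,d\nu_N$ for a probability measure $\nu_N$ on $[0,\infty)$ with $\int x\,d\nu_N\le1$. We pass to a subsequence along which $\nu_N\to\nu$, and define a finite measure $\kappa$ by
\[
C(t)=\int e_t\,d\nu,\qquad K(t)=\xi'(C(t))=\int e_t\,d\kappa.
\]
Write $(u,u')=\int uu'\,d\kappa$. Let $S$ be a uniform sign. Given $S$, let $(y(u))_{u\in L^2(\kappa)}$ be Gaussian, with mean $S(1,u)$ and covariance $(u,u')$. With $Y=y(1)$, we have $\bE[S|y]=\tanh Y$. Let $-\cN$ be the generator of the Ornstein-Uhlenbeck dynamics in which $S$ is fixed and the mode $x$ relaxes at rate $x$:
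\[
\cN e^{iy(u)}=\bigl(iy(xu)-iS(1,xu)+(u,xu)\bigr)e^{iy(u)}.
\]
Finally, let $\cA f=-\cN f+\bE[f|y]-f$. We claim that
\begin{equation}\label{e.dmft}
C(t)=\bE\bigl[S\,e^{t\cA}S\bigr].
\end{equation}

Write $\sigma=(\rho,S)$ with $\rho\in\Sigma_{N-1}$, and $H(\sigma)=H'(\rho)+SY(\rho)$. Primes will refer to the Hamiltonian $H'$. We have $Y=J'\cdot\Psi(\rho)$, where $J'$ is a standard Gaussian vector independent of $H'$ and $\Psi$ is deterministic. Moreover, $\Psi(\rho^1)\cdot\Psi(\rho^2)=\xi'(\rho^1\cdot\rho^2/N)+o(1)$, and the Jacobian of $\Psi$ has operator norm $O(N^{-1/2})$. In particular $|\cL'\Psi|\lesssim1$. By \eqref{e.grad}, the Jacobian of $\Psi_t=P_t'\Psi$ obeys the same bound on $\Omega'\supset\Omega$. The complement of $\Omega$ contributes $o(1)$ to all the expectations below.

Under $\bP'$, let $\rho$ be a Gibbs sample for $H'$, and let $S$ be an independent uniform sign. Then $d\bP/d\bP'=e^{SY}/\langle\cosh Y\rangle'$. This density has bounded moments and its inverse is tight, and the same holds with two samples. So \eqref{e.selfav} and a second moment computation give $\langle\cosh Y\rangle'\to e^{K(0)/2}$. Since $|\nabla Y|\le L$ on $\Omega$, \eqref{e.duhamel} and \eqref{e.selfav} give $P_s'\rho\cdot P_t'\rho/N\to C(s+t)$. By \eqref{e.grad}, the overlap of two independent runs from $\rho$ has conditional variance $O(1/N)$. Therefore
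\[
\Psi_s\cdot\Psi_t\to K(s+t)\quad\text{in probability}.
\]
This convergence can be differentiated in positive time variables, since the spectral theorem bounds $(\cL')^2\Psi_t$ in $L^2$. For a finite sum $u=\sum_ic_ie_{t_i}$ with $t_i>0$, let $\Psi_u=\sum_ic_i\Psi_{t_i}$ and $Y_u=J'\cdot\Psi_u$. We conclude that, under $\bP$ and jointly for finitely many $u$, the vector $(S,Y,Y_u,-\cL'Y_u)$ converges in law and in moments to $(S,y(1),y(u),y(xu))$.

Fix $z>0$ and let $r_N=z(z-\cL)^{-1}S$. We have $|r_N|\le1$ and $\langle\sum_j(1-\mu_j^2)(\partial_jr_N)^2\rangle\le z$. Let $U=U_0(S)e^{iY_u}$ for some function $U_0$. Given $(H',\rho)$, the vectors $\nabla Y$ and $\nabla Y_u$ are Gaussian under $\bP'$, with covariances of norm $O(1/N)$. We expand $\cL U$ to second order, using $\mu_j=\mu_j'+S(1-\mu_j'^2)\partial_jY+O((\partial_jY)^2)$. Cubic terms are negligible, and quadratic sums concentrate around their conditional means. Up to $o(1)$ in $L^1(\bP)$, we find that $\cL U$ equals
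\[
(\tanh Y-S)\partial_SU+U\Bigl(i\cL'Y_u+iS\sum_{j<N}(1-\mu_j'^2)\,\partial_j\Psi\cdot\partial_j\Psi_u-\sum_{j<N}(1-\rho_j\mu_j')|\partial_j\Psi_u|^2\Bigr).
\]
For $\Theta\in\{\Psi,\Psi_u\}$, we have the identity
\[
\sum_j(1-\rho_j\mu_j')\,\partial_j\Theta\cdot\partial_j\Psi_u=-\Theta\cdot\cL'\Psi_u+\sum_j(\mu_j'-\rho_j)\,(\Theta-\rho_j\partial_j\Theta)\cdot\partial_j\Psi_u,
\]
and also $(1-\rho_j\mu_j')-(1-\mu_j'^2)=\mu_j'(\mu_j'-\rho_j)$. So each of the two sums in $\cL U$ has the form $-\Theta\cdot\cL'\Psi_u+\sum_j(\mu_j'-\rho_j)h_j$, where $h_j$ does not depend on $\rho_j$ and $|h|\lesssim N^{-1/2}$. The first term converges to $(1,xu)$ or to $(u,xu)$. In the second, replacing $\mu_j'$ by $\mu_j$ costs $O(N^{-1/2})$, and \eqref{e.ibp} shows that its average against $r_NU$ or $r_NSU$ is $O(N^{-1/2})$. Thus, when tested against $r_N$, the function $\cL U$ may be replaced by the finite-$N$ counterpart of $\cA U$.

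Since $\langle SU\rangle=\langle r_N(1-\cL/z)U\rangle$, we obtain, for every $U$ in the span of the functions above,
\[
\limsup_{N\to\infty}\bigl|\bE\langle r_NS\rangle-\bE[SU]\bigr|\le\|S-(1-\cA/z)U\|_{L^2}.
\]
This span is dense and invariant under $e^{-t\cN}$, so it is a core for $\cN$ and for its bounded perturbation $\cA$. Hence $\int\frac z{z+x}\,d\nu=\bE[Sz(z-\cA)^{-1}S]$ for all $z>0$, which is \eqref{e.dmft}.

It remains to show that \eqref{e.dmft} determines $C$. In the process generated by $\cA$, the spin is resampled at rate one with mean $\tanh Y_t$, where
\[
Y_t=G_t+K(0)S_t-\int_{(0,t]}K(t-s)\,dS_s.
\]
Here $G$ is a centered stationary Gaussian process with covariance $K$, independent of $S_0$ and of the clock. Suppose that the clock rings at $t_1<\dots<t_n$ before time $t$. The probability of given outcomes $s_1,\dots,s_n$ is $\bE\prod_i\frac12(1+s_i\tanh Y_{t_i})$, with $Y$ computed along these outcomes. By Gaussian interpolation, it is an $O(n^2)$-Lipschitz function of $K$ for the supremum norm on $[0,t_n]$. Summing over the outcomes and integrating over the clock, we see that two solutions, with parameters $\beta$ and $\widetilde\beta$, satisfy
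\[
|C(t)-\widetilde C(t)|\lesssim\int_0^t\Bigl(|\beta-\widetilde\beta|+\sup_{[0,s]}|C-\widetilde C|\Bigr)ds
\]
on bounded time intervals. By Gronwall's lemma, the limit $C_\beta$ exists and is continuous in $\beta\le\beta_d$.

\step{4}{Expansion of the resolvent}

Fix $z>0$, and let $T$ be an exponential random variable with mean $1/z$. Define
\[
\ell(x)=\bE e^{-Tx}=\frac z{z+x},\qquad\bl=1-\ell,\qquad\Delta(x,x')=\operatorname{Cov}(e^{-Tx},e^{-Tx'})=\frac{z\,\bl(x)\bl(x')}{z+x+x'},
\]
and $\phi(z)=\int\ell\,d\nu=\bE C(T)$, $k=\int\ell\,d\kappa=\bE K(T)$. For a measure $\pi$, let $d_\pi(t)=\int\bl e_t\,d\pi$ and
\[
\eta_\pi=\bE d_\pi(T)=\int\ell\bl\,d\pi,\qquad V_\pi=\bE d_\pi(T)^2=\iint\Delta\,d\pi\,d\pi,\qquad M_\pi=\bE d_\pi(T)^3.
\]
Thus $V_\nu=\Var C(T)$ and $V_\kappa=\Var K(T)$. In this step we drop the index $\kappa$. Note that $\eta^3+\eta V+V^2\lesssim M$. We prove that
\begin{equation}\label{e.expansion}
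\phi\ge\psi(k),\qquad\bigl|\phi-\psi(k)-\tfrac12\psi_2(k)V\bigr|\lesssim M+z.
\end{equation}

\emph{Variational bounds.} Let $D=1+\cN/z$ and $\|W\|_-^2=\bE[WD^{-1}W]=\bE[We^{-T\cN}W]$. By \eqref{e.dmft},
\begin{equation}\label{e.var}
\phi=\sup_f\Bigl\{2\bE[Sf]-\bE[fDf]-z^{-1}\bE(f-\bE[f|y])^2\Bigr\}.
\end{equation}
If $\bE[W|y]=\tanh Y$, then $\bE[Sf]=\bE[Wf]+\bE[(S-W)(f-\bE[f|y])]$. For every such $W$, and every $f$ in the domain of $\cN$ that depends only on $y$, we deduce that
\begin{equation}\label{e.dual}
\|W\|_-^2-\|W-Df\|_-^2\le\phi\le\|W\|_-^2+z\,\bE(S-W)^2.
\end{equation}
Our trial functions are odd under $(S,y)\mapsto(-S,-y)$, so we can compute given $S=1$.

For $v\in L^2(\kappa)$, let $\hat f(v)$ be the expectation of $f(y)$ when $y(u)$ has mean $(u,v)$. We use the standard properties of this Segal-Bargmann transform~\cite[Chapter~16]{Jan}. Given $S=1$, the operator $e^{-t\cN}$ turns $\hat f(1+v)$ into $\hat f(1+e_tv)$. We have $\bE|f|^2=\bE|\hat f(1+G)|^2$, where $G$ is a standard complex Gaussian process on $L^2(\kappa)$. As functions of $v$, the exponentials $e^{(u,v)}$ and $e^{(u',v)}$ have bilinear pairing $e^{(u,u')}$. Finally, multiplying $\hat f$ by $(u,v)$ amounts to applying the creation operator $y(u)-\nabla_u$ to $f$.

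Let $F(x)=\bE\tanh(x+\sqrt kZ)$. Since $(\ell,\ell)=k-\eta$, the function $F((\ell,v))$ is the transform of $f_0=\bE_Z\tanh(y(\ell)+\sqrt\eta Z)$. The series $\Theta(p)=\sum_nF^{(n)}(k)^2p^n/n!$ is convex on $[0,k]$, with $\Theta(k)=\psi(k)$ and $\Theta''(k)=\psi_2(k)$. The chaos expansion of $f_0$ gives
\[
\bE[Sf_0]=\psi(k),\qquad\bE[f_0Df_0]=\Theta(k-\eta)+\eta\,\Theta'(k-\eta)\le\psi(k).
\]
With \eqref{e.var}, this proves the first part of \eqref{e.expansion}.

\emph{Trial functions.} For $\theta\in\mathbb R$, put $\zeta=i\theta-1$ and $\varpi(d\theta)=\frac12e^{-k|\zeta|^2/2}\sech(\pi\theta/2)\,d\theta$. From $\tanh x=1-e^{-x}\sech x$ and the Fourier transform of $\sech$, we get $F(k+x)=1-\int e^{\zeta x}\,\varpi(d\theta)$. Write
\[
A=(\ell,v),\quad B=(\bl,v),\quad Q_\theta(B)=1+i\theta B-\tfrac12\theta^2B^2,\quad\Delta[v]=\iint\Delta(x,x')v(x)v(x')\,d\kappa\,d\kappa.
\]
We define $f(y)$ and $\chi(y)$ through
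\[
\hat f(v)=F(A)+\tfrac12F''(A)\Delta[v],\qquad\hat\chi(v)=e^{K(0)/2}\int e^{i\theta A}Q_\theta(B)\,\varpi(d\theta),
\]
and we set $W=S-Se^{-SY}\chi$. Note that $\Delta[v]=\bE(e_T-\ell,v)^2$. So $f$ and $\chi$ are obtained by applying at most two creation operators to Gaussian smoothings of derivatives of $\tanh$ and $\sech$ at $y(\ell)$. They are real and have bounded moments, $f$ is odd and $\chi$ is even. In particular, $\bE[W|y]=\tanh Y$ and $\bE(S-W)^2\lesssim1$. Given $S=1$,
\[
\hat W(1+v)=1-\int e^{\zeta A}e^{-B}Q_\theta(B)\,d\varpi,\qquad\hat f(1+v)=1-\int e^{\zeta A}\bigl(1+\tfrac12\zeta^2\Delta[1+v]\bigr)\,d\varpi.
\]

\emph{The norm of $W$.} Let $(p_1,p_2,p_3)=((\ell,e_t\ell),(\ell,e_t\bl),(\bl,e_t\bl))$. Then $\bE[We^{-t\cN}W]$ equals
\[
1-2\varpi(\mathbb R)+\iint Q_\theta(\partial_u)Q_{\theta'}(\partial_{u'})\,e^{\zeta\zeta'p_1+(\zeta u'+u\zeta')p_2+uu'p_3}\Big|_{u=u'=-1}\varpi(d\theta)\varpi(d\theta').
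\]
Since $\operatorname{Re}\zeta\zeta'\le(|\zeta|^2+|\zeta'|^2)/2$, this function of $(p_1,p_2,p_3)$ has bounded derivatives on $[0,k]\times[0,K(0)]^2$. On polynomials of degree at most two, $Q_\theta(\partial_u)|_{u=-1}$ is the evaluation at $u=\zeta$. So the Taylor polynomial of order two at $(k,0,0)$ is that of $\Theta$ at $k$, evaluated at $p_1+2p_2+p_3=K(t)$. Moreover, $p_2+p_3=d(t)$, and $0\le k-p_1\le\eta(1+zt)$ because $x\ell=z\bl$. Taking $t=T$ and averaging, we get
\begin{equation}\label{e.normW}
\|W\|_-^2=\psi(k)+\tfrac12\psi_2(k)V+O(M).
\end{equation}

\emph{The residual.} On transforms, $D$ acts as $1+z^{-1}(xv,\nabla_v)$. Hence $D(e^{\zeta A}Q)=e^{\zeta A}(\zeta BQ+DQ)$ for a polynomial $Q$, and
\[
D\Delta[1+v]=B^2+2(\omega,v)+V,\qquad\text{where }\ \omega(x)=\frac1{\ell(x)}\int\Delta(x,x')\,\kappa(dx')\le K(0).
\]
The transform of $W-Df$ is therefore $-\int e^{\zeta A}\mathcal R_\theta\,d\varpi$, where
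\[
\mathcal R_\theta=\bigl(e^{-B}Q_\theta(B)-1-\zeta B-\tfrac12\zeta^2B^2\bigr)-\tfrac12\zeta^2\bigl(\zeta B\Delta[1+v]+2(\omega,v)+V\bigr).
\]
By the Cameron-Martin formula and $p_1\le k$,
\[
\|e^{\zeta A}\mathcal R_\theta\|_-^2\le e^{k|\zeta|^2}\,\bE\bigl|\mathcal R_\theta(e_{T/2}G+\bar\zeta e_T\ell)\bigr|^2.
\]
We estimate the terms of $\mathcal R_\theta$ at this random point, given $T=t$ and up to powers of $|\zeta|$.

The variable $B$ is Gaussian, with variance $p_3$ and mean $\bar\zeta p_2$. Its $L^n$ norms are thus $O(d(t)^{1/2})$, and $\operatorname{Re}B$ has exponential moments bounded uniformly in $\theta$. The first bracket vanishes to third order at $B=0$, so its mean square is $O(d(t)^3)$. Since $0\le\Delta\le1$, we have $\iint\Delta^2\le V$ and $\int(\ell\omega)^2\,d\kappa\lesssim V$. The $L^4$ norm of $\Delta[1+v]$ is therefore $O(V^{1/2})$, and $B\Delta[1+v]$ has mean square $O(d(t)V)$. Finally, $(\omega,v)$ has mean $O(V)$ and variance $(\omega,e_t\omega)$, and
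\[
\bE(\omega,e_T\omega)=\int\ell\omega^2\,d\kappa=\iiint\frac{\bl(x)^2\bl(x')\bl(x'')\,z(z+x)}{(z+x+x')(z+x+x'')}\,d\kappa^{\otimes3}\le\iiint\frac{z\,\bl(x)\bl(x')\bl(x'')}{z+x+x'+x''}\,d\kappa^{\otimes3}=M.
\]
Averaging over $T$ and integrating against $\varpi$, we obtain $\|W-Df\|_-^2\lesssim M$. The same estimates at $t=0$ show that $Df\in L^2$. Together with \eqref{e.dual} and \eqref{e.normW}, this proves \eqref{e.expansion}.

\step{5}{An approximate equation and first bounds}

From now on $\beta\in[\beta_d/2,\beta_d]$, and $d,\eta,V,M$ refer to $\nu$. We have $d_\kappa(t)=K(t)-\bE K(t+T)\le\xi''(1)d(t)$. Also,
\[
|C(t)-\phi|=\Bigl|d(t)-\int\ell(1-e_t)\,d\nu\Bigr|\le d(t)+2(1+zt)\eta,
\]
so that $\bE|C(T)-\phi|^3\lesssim M$. By Taylor's formula,
\[
k=\xi'(\phi)+\tfrac12\xi'''(\phi)V+O(M),\qquad V_\kappa=\xi''(\phi)^2V+O(M).
\]
Since $\deg\xi\ge3$, we also have $k-\xi'(\phi)\gtrsim\phi^{\deg\xi}V$. Inserting these estimates in \eqref{e.expansion} gives
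\begin{equation}\label{e.closed}
\bigl|\phi-\Phi_\beta(\phi)-\Upsilon_\beta(\phi)V\bigr|\lesssim M+z,\qquad\phi-\Phi_\beta(\phi)\gtrsim\phi^{\deg\xi}\,V,
\end{equation}
where $\Upsilon_\beta=\frac12\bigl(\psi'(\xi')\xi'''+\psi_2(\xi')\xi''^2\bigr)$. At $(\beta_d,q_d)$, with $c_*=\xi''(q_d)^2\,\bE\sech^6X$, one computes
\begin{equation}\label{e.coeff}
\Upsilon=\lambda c_*,\qquad\Phi''=-2(1-\lambda)c_*,\qquad\partial_\beta\Phi=\varsigma c_*.
\end{equation}

Fix a small $r_0\in(0,q_d/2)$, to be chosen in Step 7. The constants in \eqref{e.closed} do not depend on it. Define
\[
g=\phi-q_d,\qquad m=\sqrt{g^2+\eps},\qquad z_*=\inf\{z>0:\ \phi(z)\ge r_0\}.
\]
For $z>z_*$, our assumption on $\xi_0$ gives $\phi-\Phi_\beta(\phi)\asymp m^2$. By \eqref{e.closed},
\begin{equation}\label{e.upper}
V\lesssim m^2,\qquad zg'(z)=\eta\le\sqrt V\lesssim m.
\end{equation}
In particular $m>0$, since $V=0$ would force $\phi\equiv1$. So $\log m$ is a Lipschitz function of $\log z$ on $(z_*,\infty)$. If $\eps=0$, it follows that $g>0$ everywhere and $z_*=0$.

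The increments of $g$ are given by
\begin{equation}\label{e.incr}
g(z+w)-g(z)=\int\frac{w\,\bl(x)}{z+w+x}\,\nu(dx)=w\int_0^\infty e^{-(z+w)t}d(t)\,dt.
\end{equation}
The Laplace transform is bounded on $L^2(0,\infty)$, so $\int_0^\infty(g(z+w)-g(z))^2w^{-2}\,dw\lesssim V/z$. By \eqref{e.upper}, the function $\mathcal H(z)=\int_z^\infty m(w)^2w^{-2}\,dw$ then satisfies $\mathcal H(z)\asymp m(z)^2/z=-z\mathcal H'(z)$. Hence $z^c\mathcal H(z)$ is non-increasing for some $c>0$. This means that, for some $a'\in(a,\frac12)$,
\begin{equation}\label{e.growth}
m(w)\lesssim m(z)(w/z)^{a'}\qquad(z_*<z\le w).
\end{equation}
Since $1-\phi(w)\le1/w$, we deduce that $m(z)\gtrsim\min(1,z)^{a'}$.

For $zt\le1$, \eqref{e.incr} gives $d(t)\le2(g(z+1/t)-g(z))$. As $d$ is decreasing, we get
\begin{equation}\label{e.d}
d(t)\lesssim m(z)\max\{1,(zt)^{-a'}\}.
\end{equation}
Let $\vartheta>0$ denote a small exponent, which may decrease from line to line. If $(2+\vartheta)a'<1$, then \eqref{e.d} and $d\le1$ give $M\lesssim m^{2+\vartheta}$. We also have $z\lesssim m^{2+\vartheta}$ for $z\le1$. Expanding \eqref{e.closed} around $(\beta_d,q_d)$ and using \eqref{e.coeff}, we arrive at
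\begin{equation}\label{e.master}
\lambda V=(1-\lambda)g^2+\varsigma\eps+O(m^{2+\vartheta})\qquad(z_*<z\le1).
\end{equation}

We next show that $g$ moves at a definite rate. By \eqref{e.closed}, $m^2\lesssim V+z$. Since $z\lesssim z^{1-2a'}m^2$, there is a constant $z_1\in(0,1)$ such that $V\gtrsim m^2$ on $(z_*,z_1]$. By \eqref{e.d}, the event $\{zT\le\delta\}$ contributes $O(\delta^{1-2a'}m^2)$ to $V=\bE d(T)^2$. So $d(\delta/z)\gtrsim m$ for a small constant $\delta$, and there is a constant $\Lambda\ge2$ such that
\begin{equation}\label{e.progress}
g(\Lambda z)-g(z)\gtrsim m(z)\qquad(z_*<z\le z_1).
\end{equation}
Let $\mathsf X=\operatorname{arsinh}(g/\sqrt\eps)$ if $\eps>0$, and $\mathsf X=\log g$ if $\eps=0$. Then $\mathsf X'=g'/m$, so $\mathsf X(\Lambda z)-\mathsf X(z)\gtrsim1$ on $(z_*,z_1]$. If $\eps=0$, this gives $g(0+)=0$, and we set $z_0=0$. If $\eps>0$, it forces $z_*>0$, and $g$ has a unique zero $z_0>z_*$. Since $m(z_0)=\sqrt\eps$ and $m(z_*)\asymp1$, both $z_0$ and $z_*/z_0$ are small when $\eps\le\eps_0$ and $\eps_0$ is small.

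Consider the two intervals
\[
I_1=[\Lambda z_0,z_1]\setminus\{0\},\qquad I_2=[z_*,z_0/\Lambda],
\]
the second one being absent if $\eps=0$. On both we have $|g|\asymp m$. Since $m=\sqrt\eps\cosh\mathsf X$ when $\eps>0$, the ratio $m(w)/m(z)$ for $z\le w$ is $\gtrsim(w/z)^\vartheta$ on $I_1$, and $\lesssim(z/w)^\vartheta$ on $I_2$. Let $I$ be either interval, with endpoints $z_-<z_+$. Then \eqref{e.master} becomes
\begin{equation}\label{e.master2}
\bigl|V-(\lambda^{-1}-1)g^2\bigr|\lesssim g^2\bigl((z/z_+)^\vartheta+(z_-/z)^\vartheta\bigr)\qquad(z\in I).
\end{equation}

\step{6}{A maximum principle}

Suppose that another function $\tilde g$ has increments of the form \eqref{e.incr}, with a measure $\tilde\nu$, and that $\tilde g(z)=g(z)$. Since $\Delta(x,w)=\ell(w)\,w\bl(x)/(z+w+x)$ is symmetric, we have
\begin{equation}\label{e.compare}
V_\nu-V_{\tilde\nu}=\iint\Delta\,d(\nu-\tilde\nu)\,d(\nu+\tilde\nu)=\int\ell(w)\,(g-\tilde g)(z+w)\,(\nu+\tilde\nu)(dw).
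\end{equation}
The point is that the right side involves $g-\tilde g$ only to the right of $z$, and with a positive weight.

Let $\fa=a$ on $I_1$ and $\fa=-b$ on $I_2$, and put $\mathsf R(z)=|g(z)|z^{-\fa}$. By \eqref{e.upper}, $\log\mathsf R$ is Lipschitz in $\log z$ on $I$. For $z\in I$, we choose
\[
\tilde g(w)=g(z)(w/z)^\fa,\qquad\tilde\nu(dx)=\frac{|\sin\pi\fa|}\pi\,|g(z)|\,(x/z)^\fa\,\frac{dx}x.
\]
Here we use that $0<|\fa|<1$, and that $g$ has the sign of $\fa$. The quantity $V_{\tilde\nu}$ is the variance of $g(z)(zT)^{-\fa}/\Gamma(1-\fa)$. By \eqref{e.exponents}, it equals $(\lambda^{-1}-1)g(z)^2$.

Let $2z\le\bar z\le z_+$. For $w\ge z$, each of $\nu([w,2w])$, $\tilde\nu([w,2w])$, $|g(w)|$ and $|\tilde g(w)|$ is $O(m(z)(w/z)^{a'})$, by \eqref{e.upper} and \eqref{e.growth}. So the range $z+w>\bar z$ contributes $O(g(z)^2(z/\bar z)^{1-2a'})$ to \eqref{e.compare}. Dividing by $g(z)^2$ and using \eqref{e.master2}, we obtain
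\begin{equation}\label{e.harmonic}
\Bigl|\int_0^{\bar z-z}\Bigl(\frac{\mathsf R(z+w)}{\mathsf R(z)}-1\Bigr)\Pi_z(dw)\Bigr|\lesssim\delta(z):=(z/\bar z)^\vartheta+(z_-/z)^\vartheta,
\end{equation}
where $\Pi_z(dw)=\ell(w)(1+w/z)^\fa(\nu+\tilde\nu)(dw)/|g(z)|$. Thanks to $\tilde\nu$, the measure $\Pi_z$ dominates a constant multiple of $dw/z$ on $[z,nz]$, for each fixed $n$.

Let $\mathsf R^+(z)$ and $\mathsf R^-(z)$ be the maximum and the minimum of $\mathsf R$ on $[z,\bar z]$, and let $z\in I$ with $z\le\bar z/8$. If $\mathsf R^+(z)>\mathsf R^+(2z)$, the maximum is attained at some $z'\in[z,2z]$. At $z'$, the integrand in \eqref{e.harmonic} is non-positive. Keeping only $w\in[z',2z']$, we find $1-\mathsf R^+(2z)/\mathsf R^+(z)\lesssim\delta(z)$. As $\mathsf R^+(z)\lesssim\mathsf R^+(2z)$, this yields
\[
\mathsf R^+(z)\le\bigl(1+O(\delta(z))\bigr)\mathsf R^+(2z).
\]
In the same way, $\mathsf R^-(2z)\le(1+O(\delta(z)))\mathsf R^-(z)$. We multiply these bounds over dyadic scales. For $z\in I$ and $z\le z'\le\bar z/8$, we get
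\begin{equation}\label{e.records}
e^{-L\delta}\min_{[z',\bar z]}\mathsf R\le\mathsf R(z)\le e^{L\delta}\max_{[z',\bar z]}\mathsf R,\qquad\delta=(z'/\bar z)^\vartheta+(z_-/z)^\vartheta,
\end{equation}
where $L$ is a constant. With $\bar z=z_+$ and $z'=z_+/8$, this shows that $\mathsf R\asymp\mathsf R(z_+)$ on $I$.

On $I_1$ we thus have $g\asymp z^a$. If $\eps>0$, then $g(\Lambda z_0)\asymp\sqrt\eps$ gives $z_0\asymp1/t_\eps$. On $I_2$ we then have $-g\asymp\sqrt\eps\,(zt_\eps)^{-b}=(z\tau_\eps)^{-b}$, and $|g(z_*)|\asymp1$ gives $z_*\asymp1/\tau_\eps$. In summary,
\begin{equation}\label{e.m}
m(z)\asymp n(z):=z^a+(z\tau_\eps)^{-b}\qquad(z_*<z\le1).
\end{equation}

\step{7}{Back to the time variable}

By \eqref{e.upper} and \eqref{e.m}, and since $n\gtrsim1$ outside of $(z_*,1]$, we have
\begin{equation}\label{e.dyadic}
\nu([w,2w])\lesssim n(w),\qquad|g(w)|\lesssim n(w)\qquad\text{for all }w>0.
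\end{equation}
Recall that $a,b<1$. So $\int\min(x/z,z/x)\,d\nu\lesssim n(z)$, and the range $x\notin[z/L,Lz]$ contributes $O(L^{-\vartheta}n(z))$ to this integral. Comparing with \eqref{e.incr} and \eqref{e.progress}, we find a constant $L$ such that $\nu([z/L,Lz])\gtrsim n(z)$ on $(z_*,z_1]$. After enlarging $L$, this holds for $1/\tau_\eps\le z\le1$. The functions $ue^{-u}$ and $|e^{-u}-(1+u)^{-1}|$ are $O(\min(u,1/u))$. Therefore
\begin{equation}\label{e.time}
-tC'(t)\asymp n(1/t)\quad(1\le t\le\tau_\eps),\qquad|C(t)-q_d|\lesssim n(1/t)\quad(t>0).
\end{equation}
In particular $|C(t_\eps)-q_d|\lesssim\sqrt\eps$. Integrating $C'$ from $t_\eps$ gives \eqref{e.critical} and \eqref{e.vS}, also when $\eps=0$. The lower bound in \eqref{e.tau} follows from \eqref{e.vS}.

For the upper bound, note that $\phi^2$, $V$ and $M$ are at most $\bE C(T)^2$, and that $\psi(s)\le s$. So \eqref{e.closed} gives
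\[
\phi\le\xi''(0)\phi+L_0\bigl(\bE C(T)^2+z\bigr),
\]
with $L_0$ independent of $r_0$. Since $C(1/z_*)\le2\phi(z_*)=2r_0$, we have $\bE C(T)^2\le z/z_*+2r_0\phi$. We choose $r_0$ such that $\beta_d^2\xi_0''(0)+2L_0r_0<1$. Then $\phi(z)/z\lesssim1/z_*\asymp\tau_\eps$, and letting $z\to0$ proves \eqref{e.tau}.\qed

\section{Proof of Theorem~\ref{t.scaling}}

Let $z\in[1/\tau_\eps,1]$. By \eqref{e.time}, the decreasing function $t\mapsto(C(t/z)-q_d)/n(z)$ is $O(t^{-a}+t^b)$. By Helly's theorem, dominated convergence and the injectivity of the Laplace transform, it converges to a continuous limit whenever $g(z\,\cdot)/n(z)$ converges to the corresponding transform. It is therefore enough to study $g$.

\step{1}{The critical amplitude}

Let $\eps=0$. Put $r=\limsup_{z\to0}\mathsf R(z)\in(0,\infty)$, and take $z_j\to0$ with $\mathsf R(z_j)\to r$. Given $\delta>0$, choose $\bar z$ such that $\mathsf R\le(1+\delta)r$ on $(0,\bar z]$. At $z=z_j$ with $j$ large, the positive part of the integrand in \eqref{e.harmonic} is $O(\min(\delta,w/z))$. By \eqref{e.dyadic}, its integral is $O(\delta^{1-b})$. The integral of the negative part thus has upper limit $O(\delta^{1-b})$, and $\delta$ is arbitrary. Using the lower bound on $\Pi_z$ and the Lipschitz continuity of $\log\mathsf R$ in $\log z$, we deduce that $\mathsf R\to r$ uniformly on $[2z_j,nz_j]$, for each fixed $n$. Applying \eqref{e.records} with $z'=2z_j$ and $\bar z=nz_j$, and letting $j$ and then $n$ tend to infinity, we get $\mathsf R(z)\to r$ as $z\to0$.

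On any fixed window $[z',\bar z]$, the function $g$ depends continuously on $\beta$. So \eqref{e.records} also gives $g(z)\sim rz^a$ whenever $1/t_\eps\ll z\ll1$. We set $A_0=r/\Gamma(1-a)$.

\step{2}{The scaling function}

Let $\cG$ be a subsequential limit of $(C(t_\eps\,\cdot)-q_d)/\sqrt\eps$, and let $\fg$ be the corresponding limit of $g(\cdot/t_\eps)/\sqrt\eps$. By \eqref{e.dyadic}, the increments of $\fg$ have the form \eqref{e.incr}, with a measure $\mathfrak n$ on $(0,\infty)$ such that $\mathfrak n([w,2w])\lesssim w^a+w^{-b}$. By the previous step, $\fg(z)\sim rz^a$ as $z\to\infty$. Passing to the limit in \eqref{e.master}, we obtain
\begin{equation}\label{e.limit}
\lambda V_{\mathfrak n}=(1-\lambda)\fg^2+\varsigma\qquad\text{on }(0,\infty).
\end{equation}
Since $V_{\mathfrak n}=\bE\cG(T)^2-\fg^2$, this is the Laplace transform of \eqref{e.Gotze}.

Let $\fg_1$ and $\fg_2$ be two such limits, and let $s>1$. The function $\fg_1(s\,\cdot)$ also solves \eqref{e.limit}, and it exceeds $\fg_2$ near infinity. If these two functions met, then at their largest meeting point the left side of \eqref{e.compare} would vanish, while the right side would be positive. Hence $\fg_1(s\,\cdot)>\fg_2$ everywhere. Letting $s\downarrow1$ and exchanging the roles, we find $\fg_1=\fg_2$. This proves the convergence to $\cG$.

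\step{3}{The von Schweidler amplitude}

By \eqref{e.m}, we have $-\fg(z)\asymp z^{-b}$ for small $z$. In view of \eqref{e.limit}, the derivation of \eqref{e.harmonic} and \eqref{e.records} applies to $\fg$, with $\fa=-b$ and $z_-=0$. The argument of Step 1 then shows that $-z^b\fg(z)$ has a limit $r'>0$ as $z\to0$. Finally, we apply \eqref{e.records} on $I_2$, with a window $[z',\bar z]$ at the scale $1/t_\eps$. This gives $g(z)\sim-r'(z\tau_\eps)^{-b}$ whenever $1/\tau_\eps\ll z\ll1/t_\eps$. We set $B_0=r'/\Gamma(1+b)$. The asymptotics of $\cG$ follow from those of $\fg$, as at the beginning of this section.\qed

\section{Proof of Proposition~\ref{p.static}}\label{s.static}

\step{1}{The examples}

We have $\psi'(s)=e^{-s/2}\,\bE\sech^3(\sqrt sZ)$. Let $\bE_*$ be the average against the density proportional to $\sech^3(x)e^{-x^2/(2s)}$. Then
\begin{equation}\label{e.omega}
\omega(s):=-\frac{\psi''(s)}{\psi'(s)}=\frac12+\frac3{2s}\,\bE_*[x\tanh x].
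\end{equation}
Since $x\tanh x$ increases with $x^2$, the last expectation increases with $s$. So $s\omega(s)$ has a positive derivative, and the same is true of
\[
\frac{\psi(s)}{s\psi'(s)}=\int_0^1\exp\Bigl(\int_u^1vs\,\omega(vs)\,\frac{dv}v\Bigr)du.
\]
For $p\ge3$, the function $\psi(s)^{p-1}/s$ vanishes at $0$ and at $\infty$. By the above, it has a unique critical point, which is a non-degenerate maximum.

Now $\Phi_\beta(q)\ge q$ if and only if $\xi_0'(q)/\psi^{-1}(q)\ge\beta^{-2}$. So the transition is simple and discontinuous as soon as this ratio has a unique maximizer in $[0,1)$, which is positive and non-degenerate. We have just checked this for the pure models. For \eqref{e.MS}, the ratio is proportional to $(q^{p-1}+C^{-p}q)/\psi^{-1}(q)$. The added term is at most $C^{-p}$, and it tends to $0$ locally in $C^2$ as $C\to\infty$. The property therefore persists for $C$ large.

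\step{2}{The bounds on $\lambda$}

The inequality $\lambda<1$ follows from \eqref{e.coeff}. Let $s=\xi'(q_d)$ and $\omega=\omega(s)$, so that $\psi(s)=q_d$ and $\psi'(s)=1/\xi''(q_d)$. Since $\bE\sech^6X=\psi'(s)(\omega+4)/6$, the sign of $2\lambda-1$ is that of
\[
\mathcal D=\frac{\xi'''(q_d)}{\xi''(q_d)^2}+\frac{4-5\omega}6.
\]
If $\omega<\frac45$, then $\mathcal D>0$. Suppose that $\omega\ge\frac45$. The function $q\xi''(q)/\xi'(q)$ is non-decreasing, because $\xi'$ has non-negative coefficients. This gives $\xi'''(q_d)/\xi''(q_d)^2\ge1/s-\psi'(s)/\psi(s)$. As $\sech^3$ is positive definite, $\psi'$ is completely monotone, hence log-convex. It follows that $\psi(s)\ge\psi'(s)(e^{s\omega}-1)/\omega$. Using $x/(e^x-1)\le1-x/2+x^2/12$, we get
\[
\mathcal D\ge\frac\omega2-\frac{s\omega^2}{12}+\frac{4-5\omega}6=\frac{8-4\omega-s\omega^2}{12}.
\]
Integration by parts gives $\bE_*[3x\tanh x+x^2/s]=1$, so $\bE_*[x\tanh x]<s/(3s+1)$. By \eqref{e.omega}, this implies $\omega<2$ and $s<(8-4\omega)/(12\omega-6)$. Since $\omega^2\le12\omega-6$ on $[\frac45,2]$, we conclude that $\mathcal D>0$.\qed

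\end{document}
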